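\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\HH{\mathbb H}
\def\eps{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}

\title[Green functions and noncompact automorphism groups]
{Comparable Green functions, and the classification of domains with noncompact automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D\subset\C^n$ be a bounded smooth domain on which, for one pole, the ratio of the pluricomplex and the classical Green functions is bounded. We show that if the automorphism group of $D$ is not compact, then $D$ is biholomorphic to a polynomial ellipsoid. This proves the conjecture of E. Bedford and S. Pinchuk on pseudoconvex domains of finite type in every dimension. It also proves the conjecture of R.E. Greene and S.G. Krantz for domains with a plurisubharmonic defining function, in particular for all smooth convex domains.
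\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Green functions.}
Throughout, $D$ is a bounded domain in $\C^n$, $n\ge2$, the word \emph{smooth} means $\mathcal C^\infty$, and $\delta$ is the distance to $\partial D$. Let $G_D(\cdot,o)<0$ be the Green function of the Laplacian with pole $o$, and let
$$
g_D(z,o)=\sup\{v(z): v\in PSH(D),\ v<0,\ v\le\log|\cdot-o|+O(1)\}
$$
be the pluricomplex Green function. The function $g_D$ is biholomorphically invariant, while $-G_D(\cdot,o)$ is comparable to $\delta$ near a smooth boundary. A bound for their ratio therefore gives metric information about biholomorphic maps.

Following work of M. Carlehed \cite{Ca} and B.-Y. Chen \cite{Ch}, N. Nikolov and P.J. Thomas \cite{NT} showed that this ratio detects the type. A smooth, locally $\C$-convexifiable domain has type at most $2m$ exactly when $g_D(z,w)/G_D(z,w)\le C|z-w|^{2(n-2m)}$. We will use only the weakest bound of this kind:
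\begin{equation}\tag{G}\label{G}
\sup_{z\in D\setminus\{o\}}\frac{g_D(z,o)}{G_D(z,o)}<\infty\quad\mbox{for some } o\in D.
\end{equation}
Our aim is to show that, when the automorphism group $\Aut(D)$ is not compact, this bound already forces finite type, and even determines the form of the domain.

For smooth $D$, condition \eqref{G} holds if and only if there is $\varrho\in PSH(D)$ with $-\varrho$ comparable to $\delta$. In one direction, take $\varrho=\max\{g_D(\cdot,o),-1\}$ and use the Hopf lemma. In the other, glue a large multiple of $\varrho$ to $\log(|\cdot-o|/(2\diam D))$. In particular, \eqref{G} implies that $D$ is pseudoconvex.

\subsection{Domains with noncompact automorphism group.}
A \emph{polynomial ellipsoid} is a domain
$$
\{(z,w)\in\C^{n-1}\times\C: |w|^2+P(z)<1\},\qquad
P(z)=\sum a_{\alpha\beta}z^\alpha\bar z^\beta .
$$
Here $P$ is plurisubharmonic and positive off the origin, and the sum runs over the multi-indices with $\sum\alpha_j/m_j=\sum\beta_j/m_j=1$, for given positive integers $m_1,\dots,m_{n-1}$. The automorphisms of the unit disc in the variable $w$ lift to such a domain, so its automorphism group is not compact.

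By the theorem of B. Wong and J.-P. Rosay \cite{Wo,Ro}, the ball is the only strictly pseudoconvex domain with noncompact automorphism group, up to biholomorphism. Two conjectures have guided the study of the weakly pseudoconvex case; see the survey \cite{IK}.

The \emph{Bedford--Pinchuk conjecture} says that a smooth pseudoconvex domain of finite D'Angelo type with noncompact automorphism group is biholomorphic to a polynomial ellipsoid. Bedford and Pinchuk proved it in $\C^2$ and for Levi corank at most one \cite{BP1,BP2}, and for convex domains \cite{BP3}. A. Zimmer \cite{Z2} described the automorphism group of a general finite type domain when the orbits have at least two accumulation points.

The \emph{Greene--Krantz conjecture} \cite{GK} says that, in a smooth pseudoconvex domain, an orbit can accumulate only at boundary points of finite type. For convex domains, Zimmer \cite{Z1} proved it when the orbits accumulate on two different closed complex faces.

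To our knowledge, the first conjecture has remained open for $n\ge3$ even for real-analytic boundaries, and the second even for convex domains.

\subsection{Notations.}
We write $A\lesssim B$ if $A\le CB$ for some constant $C$, and $A\asymp B$ if also $B\lesssim A$. The unit disc is $\D$, and $\HH=\{W\in\C:\Re W>0\}$. For a holomorphic vector field $Z$, we put $\Div Z=\sum\partial Z_k/\partial z_k$.

Let $D$ be smooth. For $z$ near $\partial D$, $\pi(z)$ is the closest boundary point. For $a\in\partial D$, let $\nu_a$ be the inner unit normal and $\ell_a(X)=\langle X,\nu_a\rangle$, so that $\ker\ell_a$ is the complex tangent space. Fix $R>0$ such that all the balls $B_a=B(a+R\nu_a,R)$ lie in $D$, and set
$$
\Pi_a(z)=\frac{\Re\ell_a(z-a)-|z-a|^2/(2R)}{|\ell_a(z-a)|^2},\qquad z\in B_a .
$$
Up to a constant factor, this is the pluricomplex Poisson kernel of $B_a$ at $a$, in the sense of \cite{BrP}.

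Recall that a smooth pseudoconvex domain carries a plurisubharmonic function comparable to $-\delta^\eta$ for some $\eta>0$ \cite{DF1}. Hence it is \emph{taut}: a limit of holomorphic maps from a domain into $D$ takes its values either in $D$ or in $\partial D$.

\subsection{The classification.}

\begin{theorem}\label{main}
Let $D\subset\C^n$ be a bounded smooth domain satisfying \eqref{G}. If $\Aut(D)$ is not compact, then there is a biholomorphism from $D$ onto a polynomial ellipsoid, and it extends to a diffeomorphism of the closures. In particular, $D$ is of finite type.
\end{theorem}

We assume no convexity, no bound on the type, and no boundary regularity of the automorphisms. The next proposition is essentially known. We include a proof for completeness.

\begin{proposition}\label{examples}
A bounded smooth domain satisfies \eqref{G} if it is pseudoconvex of finite type, or convex, or has a defining function which is plurisubharmonic in $D$ near $\partial D$.
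\end{proposition}

Together, these two statements give the following.

\begin{corollary}
A bounded, smooth, pseudoconvex domain of finite type in $\C^n$ has noncompact automorphism group if and only if it is biholomorphic to a polynomial ellipsoid.
\end{corollary}

By \cite{DF2}, this covers all bounded pseudoconvex domains with real-analytic boundary.

\begin{corollary}
Let $D\subset\C^n$ be a bounded smooth domain which is convex or has a plurisubharmonic defining function. If $\partial D$ has a point of infinite type, then $\Aut(D)$ is compact.
\end{corollary}

We do not settle the Greene--Krantz conjecture for all smooth pseudoconvex domains, since \eqref{G} can fail, for instance on worm domains. Note also that \eqref{G} does not imply a corresponding lower bound for the Kobayashi distance. Indeed, A. Edigarian \cite{Ed} has found a smooth domain with a plurisubharmonic defining function which is not Kobayashi complete.

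\subsection{Half-plane flows.}
The proof goes through the following notion.

\begin{definition}
A \emph{half-plane flow} on $D$ consists of a holomorphic vector field $Y$ and a continuous function $u:D\to(0,\infty]$, $u\not\equiv\infty$, with these properties: $-u$ is plurisubharmonic, the complex flow $\psi_W(z)$ of $Y$ exists in $D$ for $\Re W>-u(z)$, and
$$
u\circ\psi_W=u+\Re W .
$$
Its \emph{mass} at $a\in\partial D$ is $\sigma(a)=\inf_{B_a}u/\Pi_a\in[0,\infty)$.
\end{definition}

The maps $\psi_{it}$, $t\in\R$, then form a group of automorphisms. The Cauchy inequality and the Hopf lemma give
\begin{equation}\label{growth}
|Y|\lesssim1/u\lesssim1/\delta .
\end{equation}

Condition \eqref{G} is used only in the next proposition.

\begin{proposition}\label{flow}
Let $D$ be as in Theorem \ref{main}, with $\Aut(D)$ not compact. Then $D$ carries a half-plane flow whose mass is not identically zero.
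\end{proposition}

By \eqref{growth}, the following result applies to $Z=iY$.

\begin{proposition}\label{smooth}
Let $D$ be a bounded smooth domain, and let $Z$ be the holomorphic vector field generating a one-parameter group of automorphisms of $D$. If $|Z|\lesssim\delta^{-N}$ for some $N$, then $Z$ is smooth on $\overline D$.
\end{proposition}

A maximum principle for the mass then selects a good fixed point.

\begin{proposition}\label{point}
Let $D$ be a bounded, smooth, pseudoconvex domain with a half-plane flow such that $\sigma\not\equiv0$. Then there is $q\in\partial D$ with $\sigma(q)>0$ which lies on no nonconstant analytic disc in $\partial D$.

In orthonormal affine coordinates $x=(z,w)$ centered at $q$, with $w=\ell_q(x)$, a nonzero real multiple of $Y$ has the form
\begin{equation}\label{jet}
-w^2\partial_w-w(Az+wb)\cdot\partial_z+O(|x|^3),
\end{equation}
where $b\in\C^{n-1}$ and each eigenvalue $\lambda$ of the matrix $A$ satisfies $0<\Re\lambda\le1$.
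\end{proposition}

\begin{theorem}\label{model}
Let $D$ be as in Proposition \ref{point}. Then $D$ is biholomorphic to a polynomial ellipsoid.
\end{theorem}

The general plan is that of Bedford and Pinchuk \cite{BP1,BP2,BP3}: produce a parabolic group by scaling, and study the weighted Taylor expansion of its generator at a fixed point. The algebraic Step 4 in the proof of Theorem \ref{model} is close to their analysis of polynomial models, and to that of M. Kol\'a\v r, F. Meylan and D. Zaitsev \cite{KMZ}. The difference here is that no polynomial model is known in advance. The weights come from the matrix $A$, and the positivity of the mass, which is inherited from the Green function, forces the boundary to respect them.

Propositions \ref{examples} and \ref{smooth} are proved in Section \ref{secreg}, Proposition \ref{flow} in Section \ref{secflow}, and Proposition \ref{point} in Section \ref{secpoint}. Theorems \ref{model} and \ref{main} are proved in Section \ref{secmodel}.

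\section{Proofs of Propositions \ref{examples} and \ref{smooth}}\label{secreg}

\begin{proof}[Proof of Proposition \ref{examples}]
It is enough to find a function comparable to $-\delta$ which is plurisubharmonic near $\partial D$, and to take its maximum with a small negative constant. In the last two cases we may use $-\delta$ or the defining function.

Let $D$ be of finite type, and denote the Levi form by $\mathcal L$. By Catlin's theorem \cite{Cat}, there are $\eta\in(0,1)$ and finitely many open sets $U_i$ covering $\partial D$ with the following property. For large $k$ there is a smooth function $\lambda_{ik}$ on $D\cap U_i$ with $|\lambda_{ik}|\le1$ and $\mathcal L\lambda_{ik}(X)\gtrsim2^{k\eta}|X|^2$ where $\delta<2^{-k}$.

Take $\chi_i\in\mathcal C_0^\infty(U_i)$ without common zero on $\partial D$, and $\chi\in\mathcal C_0^\infty(1/4,1)$ equal to $1$ on $[1/3,2/3]$. Put $\chi_{ik}=\chi_i\,\chi(2^k\delta)$ and
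$$
\varrho=-\delta+\delta^{1+\eta/4}+\sum_{i,k}2^{-k(1+\eta/2)}\chi_{ik}^2e^{\lambda_{ik}} .
$$
For real functions $f,\lambda$ we have $\mathcal L(f^2e^\lambda)\ge e^\lambda(f^2\mathcal L\lambda+2f\mathcal Lf-2|\partial f|^2)$. Hence, close to $\partial D$,
$$
\mathcal L\varrho(X)\ge-\mathcal L\delta(X)-\tfrac12|\mathcal L\delta(X)|
+c\,\delta^{\eta/4-1}|\partial\delta(X)|^2+c\,\delta^{1-\eta/2}|X|^2 .
$$
By pseudoconvexity, the sum of the first two terms is at least $-C|X||\partial\delta(X)|$. The sum of the last two is at least $2c\,\delta^{-\eta/8}|X||\partial\delta(X)|$. So $\varrho$ is plurisubharmonic near $\partial D$, and $\varrho/\delta\to-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Let $r$ be a defining function and $r_k=\partial r/\partial z_k$, with $\sum|r_k|^2=1$ on $\partial D$. The components $Z_k$ have distribution boundary values, denoted by the same letters. We must show that these are smooth.

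{\bf Step 1.} \emph{The distribution $H=\sum r_kZ_k$ is smooth on $\partial D$.}

Let $\phi_t$ be the flow of $V=Z+\overline Z$. The operators $U_tf=(f\circ\phi_t)\det\phi_t'$ are unitary on $L^2(D)$ and commute with the Bergman projection. Moreover,
$$
\tfrac d{dt}U_tf=U_t(Vf+f\Div Z)
$$
pointwise. By Bell's lemma \cite{Be}, a holomorphic polynomial $h$ is the Bergman projection of a function $f\in\mathcal C^\infty(\overline D)$ vanishing on $\partial D$ to any prescribed order. If this order is high enough, $Vf+f\Div Z$ is bounded, so $\|U_th-h\|_{L^2}\lesssim|t|$. By Fatou's lemma, $Zh+h\Div Z\in L^2(D)$. Taking $h=1,z_1,\dots,z_n$, we see that $\Div Z$ and $Z$ are in $L^2(D)$.

Now let $f\in\mathcal C^\infty(\overline D)$ be arbitrary. The real divergence of $fV$ is integrable. Its integral is zero, because $\int_D(f\circ\phi_t)|\det\phi_t'|^2$ does not depend on $t$. So the flux of $fV$ through $\{r=-s\}$ tends to $0$ with $s$. This means that $\Re H=0$.

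The boundary value $h$ of a holomorphic function of polynomial growth satisfies $(\Lambda+iT_0)h=0$. Here $\Lambda$ is the Dirichlet-to-Neumann operator, and $T_0$ is a unit tangent field orthogonal to the complex tangent space. The principal symbol $|\xi|-\xi(T_0)$ vanishes on only one half-line in each cotangent space. Therefore the wave front set of $H$ lies in these half-lines. Since $\overline H=-H$, it is also invariant under $\xi\mapsto-\xi$, so it is empty.

{\bf Step 2.} \emph{An estimate on $\partial D$.}

The fields $L_k=\partial_k-r_k\sum_l\bar r_l\partial_l$ span the complex tangent bundle. Put $c_{kj}=\partial\bar\partial r(L_k,\overline L_j)$. For a suitable tangent field $T$, we have $[L_k,\overline L_j]=c_{kj}T$ modulo the $L_l$ and $\overline L_l$. For $F:\partial D\to\C^n$, set
$$
\vartheta F=\sum_kL_kF_k,\qquad
\mathcal BF=\Bigl((\overline L_jF_k)_{j,k},\ \bigl(T\sum_kc_{kj}F_k\bigr)_j\Bigr).
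$$
With norms and products in $L^2(\partial D)$, two integrations by parts give
$$
\|\vartheta F\|^2=\sum_{j,k}\bigl(\langle\overline L_jF_k,\overline L_kF_j\rangle+\langle c_{kj}TF_k,F_j\rangle\bigr)
+O\bigl(\|F\|(\|F\|+\|\vartheta F\|+\|\mathcal BF\|)\bigr).
$$
Hence, for $F$ in the Sobolev space $W^1$,
\begin{equation}\label{basic}
\|\vartheta F\|\lesssim\|F\|+\|\mathcal BF\| .
\end{equation}
We have $\overline L_jZ_k=0$, and so $\sum_kc_{kj}Z_k$ equals $\overline L_jH$ plus a smooth multiple of $H$. By Step 1, these sums are smooth, and so is $\mathcal BZ$.

{\bf Step 3.} \emph{Conclusion.}

Suppose that $Z\in W^{s-1}\setminus W^s$ for some $s$. Let $\Delta\ge0$ be the Laplacian of $\partial D$, and set
$$
A_\eps=(1+\Delta)^{s/2}(1+\eps\Delta)^{-1},\qquad F^\eps=A_\eps Z/\|A_\eps Z\| .
$$
Then $F^\eps\in W^1$. As $\eps\to0$, we have $\|A_\eps Z\|\to\infty$ and $F^\eps\to0$ in $W^{-1}$.

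If $S$ is a differential operator of order $d$, the operators $[S,A_\eps]A_\eps^{-1}$ form a bounded family of pseudodifferential operators of order $d-1$. It follows that, in $L^2$,
$$
\sum_kr_kF^\eps_k\to0,\qquad\sum_kc_{kj}F^\eps_k\to0,\qquad\mathcal BF^\eps=C_\eps F^\eps+o(1),
$$
where $(C_\eps)$ is a bounded family of order $0$. For a smooth function $g$, the commutators $[g,C_\eps]$ are bounded of order $-1$, so $gC_\eps F^\eps=C_\eps(gF^\eps)+o(1)$.

Along a sequence, $|F^\eps|^2$ converges weakly to a probability measure $\mu$. Write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$. By \eqref{basic},
$$
\limsup\|\vartheta(gF^\eps)\|\le C\Bigl(\|g\|_\mu+\sum_j\|\overline L_jg\|_\mu\Bigr),
$$
with $C$ independent of $g$. Let $a$ be a point of the support of $\mu$ at maximal distance from the origin. We apply the last inequality to $g$ and to $(z_l-a_l)g$, and use the identity
$$
F_l=\vartheta((z_l-a_l)F)-(z_l-a_l)\vartheta F+\bar r_l\sum_kr_kF_k
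$$
with $F=gF^\eps$. For $g$ supported in $B(a,2\eta)$, we get
$$
\|g\|_\mu\le C'\eta\Bigl(\|g\|_\mu+\sum_j\|\overline L_jg\|_\mu\Bigr).
$$

Fix $\eta<1/(2C')$. Take $g=\chi e^{t\langle z-a,a\rangle}$, where $\chi$ is a cutoff function equal to $1$ on $B(a,\eta)$. On the support of $\mu$ we have $\Re\langle z-a,a\rangle\le-|z-a|^2/2$, so $\|g\|_\mu\lesssim e^{-t\eta^2/2}$. This is impossible as $t\to\infty$, since $a$ belongs to the support of $\mu$.
\end{proof}

\section{Proof of Proposition \ref{flow}}\label{secflow}

We will use the following form of the Phragm\'en--Lindel\"of principle. If $U>0$ is superharmonic on $\HH$, or identically $\infty$, then
\begin{equation}\label{PL}
\inf_{W\in\HH}\frac{U(W)}{\Re W}=\liminf_{x\to+\infty}\frac{U(x)}x .
\end{equation}
Indeed, let $c>0$ be less than the right hand side. Then $c\Re W-U$ is bounded above on each of the two quadrants, and hence is nonpositive on $\HH$.

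The next lemma goes back to Bedford and Forn\ae ss \cite{BF}.

\begin{lemma}\label{conormal}
Let $D$ be smooth and pseudoconvex, and let $f$ be a holomorphic map from a simply connected manifold into $\partial D$. Then there is a smooth function $c>0$, unique up to a constant factor, such that $\ell_f/c$ is holomorphic.
\end{lemma}

\begin{proof}
The image of $df$ consists of Levi null vectors. By pseudoconvexity, they are Levi orthogonal to $\ker\ell_f$. So the antiholomorphic derivatives of $\ell_f$ are multiples of $\ell_f$. Thus $\ell_f/\ell_f(X)$ is holomorphic wherever the constant vector $X$ is not in $\ker\ell_f$.

There, the pseudoconvex sets $\{(\zeta,w):f(\zeta)+\eps wX\in D\}$ converge smoothly, as $\eps\to0$, to $\{|\arg w+\arg\ell_f(X)|<\pi/2\}$. The Levi condition on the two sides shows that $\arg\ell_f(X)$ is pluriharmonic. So, locally, there is a holomorphic function $h$ with $c:=h\,\ell_f(X)>0$. The ratio of two local solutions is positive and holomorphic, hence constant. The lemma follows by monodromy.
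\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
Put $\varrho=\max\{g_D(\cdot,o),-1\}$, so that $-\varrho\asymp\delta$.

{\bf Step 1.} \emph{The vector field.}

By H. Cartan's theorem, there are $\varphi_j\in\Aut(D)$ such that $\varphi_j$ and $\varphi_j^{-1}$ converge locally uniformly to maps into $\partial D$. Fix a closed ball $B\subset D$ centered at $o$, and put
$$
\eps_j=\min_B\delta\circ\varphi_j,\qquad y_j=\varphi_j^{-1}(o),\qquad d_j=\eps_j^{-1}\,\delta\circ\varphi_j .
$$
Passing to a subsequence, and exchanging $\varphi_j$ and $\varphi_j^{-1}$ if necessary, we may assume that
\begin{equation}\label{order}
\eps_j\le\delta(y_j).
\end{equation}
Let $\varphi=\lim\varphi_j$.

The functions $v_j=\eps_j^{-1}\varrho\circ\varphi_j$ are plurisubharmonic, with $-v_j\asymp d_j$ and $\min_Bd_j=1$. Comparison with the harmonic measure of $B$ gives
\begin{equation}\label{lower}
d_j\ge c_K>0\quad\mbox{on each compact set }K\subset D .
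\end{equation}
We may also assume that $v_j$ converges almost everywhere to a plurisubharmonic function $v\not\equiv-\infty$.

By \eqref{lower} and the Cauchy inequality for $\varphi_j^{-1}$, the matrices $M_j=\eps_j(\varphi_j')^{-1}$ are locally bounded. We may assume that $M_j\to M$. In the directions of $\ker\ell_{\pi(\varphi_j(z))}$, the domain contains discs centered at $\varphi_j(z)$ of radius $\gtrsim\sqrt{\eps_j}$. Hence $M(z)$ vanishes on $\ker\ell_{\varphi(z)}$.

We now lift everything to the universal cover $\widetilde D$, without changing notation. Let $c$ be given by Lemma \ref{conormal} for $\varphi$. There is a holomorphic vector field $Y$ on $\widetilde D$ such that
$$
M(z)X=\frac{\ell_{\varphi(z)}(X)}{c(z)}\,Y(z),\qquad X\in\C^n .
$$

{\bf Step 2.} \emph{Its flow.}

Let $z_j\to z$, and suppose that $d_j(z_j)\to c(z)\tau$ along a subsequence, where $\tau\in(0,\infty]$. Choose $X$ with $\ell_{\varphi(z)}(X)=c(z)$, and consider the curves
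$$
\gamma_j(W)=\varphi_j^{-1}\bigl(\varphi_j(z_j)+\eps_jWX\bigr),
$$
lifted so that $\gamma_j(0)=z_j$. By Taylor's formula for the signed distance, they are eventually defined on each compact subset of $\{\Re W>-\tau\}$, and
\begin{equation}\label{depth}
d_j(\gamma_j(W))\to c(z)(\tau+\Re W).
\end{equation}
By tautness, a subsequence converges to a map $\gamma$ from this half-plane to $\widetilde D$, and $\gamma'=M(\gamma)X$. The map $\varphi\circ\gamma$ is constant. So $1/c\circ\gamma$ is holomorphic and real, hence constant too. Therefore $\gamma'=Y(\gamma)$.

If $\tau<\infty$, then \eqref{lower} and \eqref{depth} show that $\gamma(W)$ leaves every compact set as $W\to-\tau$. In all cases, then, $\tau$ is the time of existence of the backward real integral curve of $Y$ through $z$. Thus $\tau=:u(z)$ depends only on $z$.

We have shown that $d_j(z_j)\to c(z)u(z)$ whenever $z_j\to z$. It follows that $u$ is continuous. Also, $-v\asymp cu$ almost everywhere, and hence everywhere, by averaging over small balls. In particular $u$ is finite almost everywhere. By \eqref{depth}, the flow of $Y$ satisfies $u\circ\psi_W=u+\Re W$, and we have seen that $c\circ\psi_W=c$.

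By Oka's lemma, $-\log d_j$ is plurisubharmonic, and so is the limit $-\log(cu)$. Composing with the flow, we find that $-\log(c(z)(u(z)+\Re W))$ is plurisubharmonic on the tube $\{\Re W>-u(z)\}$. This tube is therefore pseudoconvex over each ball, which means that $-u$ is plurisubharmonic.

{\bf Step 3.} \emph{Descent to $D$.}

The function $U(z,W)=-v(\psi_W(z))$ is plurisuperharmonic, and comparable to $c(z)(u(z)+\Re W)$. For a small ball $O\subset\widetilde D$, put
$$
s(O)=\inf_{O\times\HH}U/\Re W\asymp\inf_Oc .
$$
Let $O'\subset O$ be two such balls with the same center $z'$. Each point of $O\times\HH$ lies on a curve
$$
W\mapsto\Bigl(z'+\frac{z-z'}{1+\eps W},\,W\Bigr),\qquad z\in O,\ \eps>0 .
$$
Applying \eqref{PL} on these curves, we get $s(O)\ge s(O')$, so $s(O)=s(O')$. Since $s$ is monotone under inclusion and $\widetilde D$ is connected, $s(O)$ is the same for all small balls.

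Consequently, $c$ is bounded above and below by positive constants. A deck transformation multiplies $c$ by a constant, which must then be $1$. So $c$, $Y$ and $u$ are defined on $D$, and $(Y,u)$ is a half-plane flow.

{\bf Step 4.} \emph{The mass.}

Let $a=\lim y_j$ and $z\in B_a$. We use the invariance and the monotonicity of the pluricomplex Green function, and its explicit form in a ball:
$$
g_D(\varphi_j(z),o)=g_D(z,y_j)\le g_{B_{\pi(y_j)}}(z,y_j)=-(2+o(1))\,\delta(y_j)\Pi_a(z).
$$
By \eqref{order} and $-\varrho\asymp\delta$, this gives $u\gtrsim\Pi_a$ on $B_a$. So $\sigma(a)>0$.
\end{proof}

\section{Proof of Proposition \ref{point}}\label{secpoint}

\begin{lemma}\label{mass}
Let $a\in\partial D$.
\begin{enumerate}
\item[(i)] Let $\gamma:\HH\to D$ be holomorphic, with $x(\gamma(x)-a)\to X$ as $x\to+\infty$ and $\ell_a(X)>0$. Then $u(\gamma(W))\ge\sigma(a)\Re W/\ell_a(X)$ on $\HH$.
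\item[(ii)] We have $\sigma(a)=\inf_{\ell_a(X)=1}\liminf_{s\to0^+}s\,u(a+sX)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements follow from \eqref{PL}. For (i), note that $\Pi_a(\gamma(x))/x\to1/\ell_a(X)$. For (ii), the ball $B_a$ is the union of the discs $W\mapsto a+X/(W+|X|^2/(2R))$, $W\in\HH$, with $\ell_a(X)=1$. On these discs, $\Pi_a=\Re W$.
\end{proof}

We now prove the proposition, in four steps.

{\bf Step 1.} \emph{Choice of $q$.}

There is $C_0>0$ such that $\log|\ell_a(\nu_p)|\ge-C_0|a-p|^2$ for all sufficiently close $a,p\in\partial D$. The function $\sigma$ is upper semicontinuous by its definition. Let $q$ be a maximum point of $\log\sigma(a)+2C_0|a|^2$. Then $\sigma(q)>0$.

Suppose that $f$ is a nonconstant analytic disc in $\partial D$ with $f(0)=q$. After a restriction, we may assume that $f$ is holomorphic near $\overline\D$ and has small image. Let $c$ be as in Lemma \ref{conormal}, with $c(0)=1$.

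Fix $\zeta_0\in\overline\D$ and a vector $X_0$ with $\ell_{f(\zeta_0)}(X_0)=c(\zeta_0)$. Since $\ell_f/c$ is holomorphic, $X_0$ is the value at $\zeta_0$ of a holomorphic map $X$ with $\ell_f(X)=c$. For large $C$,
$$
\Gamma(\zeta,W)=f(\zeta)+X(\zeta)/(W+C)\in B_{f(\zeta)},\qquad\zeta\in\overline\D,\ W\in\HH .
$$
We apply Lemma \ref{mass}(i) at $q$ to the curve $W\mapsto\Gamma(\zeta_0/(1+\eps W),W)$, noting that $\ell_q(f'(0))=0$. Letting $\eps\to0$, we obtain $u(\Gamma(\zeta_0,W))\ge\sigma(q)\Re W$. As $X_0$ was arbitrary, Lemma \ref{mass}(ii) gives $\sigma\circ f\ge c\,\sigma(q)$.

The function $\log c-\log|\ell_f(\nu_q)|$ is harmonic and vanishes at $0$. So the mean of $\log\sigma(f)+2C_0|f|^2$ on the unit circle exceeds its value at $0$ by at least $C_0$ times the mean of $|f-q|^2$. This contradicts the choice of $q$.

{\bf Step 2.} \emph{The $2$-jet of $Y$.}

We use the coordinates of the statement. Where $u=\infty$, we have $Y=0$. Elsewhere, the disc $\zeta\mapsto\psi_{\zeta u(x)}(x)$ lies in $D$. By tautness and Step 1, these discs converge to a constant as $x\to0$. Hence
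\begin{equation}\label{small}
|Y(x)|=o(1/u(x)),\qquad x\to0 .
\end{equation}
For small $\zeta\in\C^{n-1}$ we have $u(s\zeta,s^2)\ge\sigma(q)\Pi_q(s\zeta,s^2)\gtrsim s^{-2}$. So $Y(s\zeta,s^2)=o(s^2)$ as $s\to0$. By Proposition \ref{smooth}, $Y$ is smooth on $\overline D$. It follows that $Y=Q+O(|x|^3)$, where $Q$ is quadratic and divisible by $w$. Since the real flow of $iY$ preserves $\partial D$, the $w$-component of $Q$ is real on $\{\Re w=0\}$. It therefore equals $-\beta w^2$ with $\beta\in\R$.

We claim that $\beta\ne0$. Put $u_s(x)=s\,u(sx)$. By Lemma \ref{mass}(ii), these functions stay bounded at some point along some sequence $s\to0$. So a subsequence converges in $L^1_{\rm loc}$ on $\{\Re w>0\}$ to a plurisuperharmonic function $u_0\ge0$. By Liouville's theorem, $u_0$ does not depend on $z$. The equation $Yu=1/2$, in the sense of distributions, gives $Qu_0=1/2$ in the limit. Hence $\beta\neq0$.

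From now on we replace $Y$ by $Y/\beta$, and reparametrize the group $\psi_{it}$ accordingly. Then $Y$ has the form \eqref{jet}. The function $u$ is left unchanged, so Lemma \ref{mass} and \eqref{small} remain valid.

{\bf Step 3.} \emph{An orbit tending to $q$.}

\begin{lemma}\label{orbit}
For each integer $k\ge5$ there are $x_0\in D$ and $\eta>0$ such that the orbit $x(t)=(z(t),w(t))=\psi_{it}(x_0)$ satisfies, as $t\to+\infty$,
$$
z(t)=O(t^{-1+1/k}),\qquad w(t)=-i/t+O(t^{-1-\eta}),
$$
$$
\delta(x(t))\asymp t^{-2},\qquad|\det\psi_{it}'(x_0)|\asymp t^{-2-\Re\tr A}.
$$
\end{lemma}

\begin{proof}
Extend $Y$ smoothly across $\partial D$. In the equation $\dot x=iY(x)$, substitute
$$
s=t^{-1/k},\qquad z=s^{k-1}\zeta,\qquad w=s^k(\omega-i).
$$
In the time variable $\log t$, we obtain a smooth autonomous system:
$$
s'=-s/k,\qquad\omega'=-\omega-i\omega^2+O(s^{k-3}),
$$
$$
\zeta'=(1-1/k)\zeta-(1+i\omega)\bigl(A\zeta+s(\omega-i)b\bigr)+O(s^{k-2}).
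$$
The origin is an equilibrium, and its stable subspace projects onto the $(s,\omega)$-space. By the stable manifold theorem, for all small $(s_0,\omega_0)$ there is a bounded $\zeta_0$ such that the solution starting from $(s_0,\omega_0,\zeta_0)$ tends to $0$ exponentially in $\log t$.

Fix $\omega_0>0$, then take $s_0>0$ very small, and start at time $t=s_0^{-k}$. The initial point satisfies $\Re w=s_0^k\omega_0\gg|x|^2$, so it lies in $D$. The solution is thus an orbit of $\psi_{it}$, and the first two estimates hold.

Let $r=-\Re w+O(|x|^2)$ be a defining function. Its derivative along the flow is $hr$ with $h$ smooth, and \eqref{jet} gives $h=2\Im w+O(|x|^2)$. Also, $\Div Y=-(2+\tr A)w+O(|x|^2)$. Integrating $h$ and $i\Div Y$ along the orbit gives the last two estimates.
\end{proof}

{\bf Step 4.} \emph{The eigenvalues of $A$.}

For $X\in\C^n$, write $J(t)=\psi_{it}'(x_0)X=(J^z,J^w)$, and put $\Xi=(J^z,t^{1/2}J^w)$. By \eqref{jet} and Lemma \ref{orbit}, the variational equation reads
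$$
t\,\dot\Xi=\left(\begin{pmatrix}-A&0\\0&-3/2\end{pmatrix}+O(t^{-\eta'})\right)\Xi,\qquad\eta'>0 .
$$
Let $Ae=\lambda e$, $e\neq0$. The perturbation is exponentially small in $\log t$. So there is a solution $\Xi=t^{-\lambda}((e,0)+o(1))$; see \cite[Chapter X]{Ha}. Let $X$ be the corresponding vector.

By tautness and Step 1, $\psi_{it}\to q$ locally uniformly on $D$. Hence $J(t)\to0$, and $\Re\lambda>0$.

Suppose that $\Re\lambda>1$. The vector $Y(x_0)$ gives the solution $J(t)=Y(x(t))$, for which the last component of $\Xi$ dominates. So $X$ and $Y(x_0)$ span a complex plane, on which $\psi_{it}'(x_0)=o(1/t)$. This plane contains a unit vector whose image lies in $\ker\ell_{\pi(x(t))}$. In that direction, $D$ contains a disc centered at $x(t)$ of radius $\gtrsim\delta(x(t))^{1/2}\asymp1/t$. The Cauchy inequality for $\psi_{-it}$ on this disc gives a contradiction. Hence $\Re\lambda\le1$. \qed

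\section{Proofs of Theorems \ref{model} and \ref{main}}\label{secmodel}

\begin{proof}[Proof of Theorem \ref{model}]
We keep the normalization of Section \ref{secpoint}. Let $\lambda_1,\dots,\lambda_{n-1}$ be the eigenvalues of $A$, and put $\mu_j=\Re\lambda_j\in(0,1]$ and $\mu_*=\min\mu_j$.

Given positive numbers $\kappa_j$, we write $s^\kappa z=(s^{\kappa_j}z_j)_j$. The monomial $z^\alpha\bar z^\beta$ has \emph{weight} $\langle\alpha+\beta,\kappa\rangle$ and \emph{holomorphic weight} $\langle\alpha,\kappa\rangle$. It is \emph{mixed} if $\alpha\ne0$ and $\beta\ne0$. The field $z^\alpha\partial_j$ has weight $\langle\alpha,\kappa\rangle-\kappa_j$. The weight of a series is the least weight of its terms.

{\bf Step 1.} \emph{Normal form.}

Near $q$, the domain is defined by $r=\Phi(z,v)-\Re w<0$, where $v=\Im w$. After a formal change of coordinates $w\mapsto w+O(|x|^2)$ (see \cite{CM}), we have
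$$
\Phi=\sum_{k\ge0}v^kP_k(z),
$$
where all the monomials of the series $P_k$ are mixed.

Write $Y=Y'+Y^w\partial_w$. The tangency condition $\Im(Yr)=0$ becomes
\begin{equation}\label{tangent}
2\Im(Y'\Phi)=\Im\bigl(Y^w(1+i\Phi_v)\bigr)\quad\mbox{for }w=\Phi+iv .
\end{equation}
Since $Y(0,iv)=O(v^2)$, the terms of \eqref{tangent} without $\bar z$ show that $w^2$ divides $Y^w$. Thus
$$
Y^w=-w^2(1+O(|x|)),\qquad Y'=C-wE+O(w^2),
$$
where $C$ and $E$ are formal holomorphic vector fields in $z$, and $E$ has linear part $A$. The coefficients of $v^0$ and $v^1$ in \eqref{tangent} give
\begin{align}
\Im(CP_0)&=P_0\Im(EP_0)+P_0^2\,O(|z|),\label{eq0}\\
\Re(EP_0)&=P_0+\Im(CP_1)-P_1\Im(EP_0)+P_0\,O(|z|).\label{eq1}
\end{align}

A formal change of the variables $z$ alone preserves all of this, and puts $E$ in Poincar\'e--Dulac normal form. Then $A$ is in Jordan form, and $E$ contains only terms $z^\alpha\partial_j$ with $\langle\alpha,\lambda\rangle=\lambda_j$. So $E$ is a polynomial field of $\mu$-weight $0$, with semisimple part $\sum\lambda_jz_j\partial_j$.

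Fix an integer $N>10/\mu_*$. Truncating the formal changes, we get holomorphic coordinates near $q$ in which $\Phi$ and $Y$ agree with the above series up to $O(|x|^N)$. The estimates of Lemma \ref{orbit} persist in these coordinates.

{\bf Step 2.} \emph{The weight of $P_0$.}

For $0\le\theta\le1$, consider the weights $\kappa_j=1-\theta+\theta\mu_j\in[\mu_*,1]$. When $\theta=0$, the series $P_0$ has weight at least $2$. Let $\theta$ be the largest value for which this holds. We first prove two facts about the corresponding weights $\kappa$.

(a) \emph{The coefficients of $C$ have weight greater than $2$.}

Let $x_s=(s^\kappa\zeta,s^2)$ with $\zeta$ small. The monomials of $P_0$ have degree and weight at least $2$. So at the point $\tau x_s$, $|\tau|\le2$, we have
$$
|\Phi|\lesssim|\tau|^2s^2(|\zeta|^2+o(1)),\qquad s\to0 .
$$
If $\tau=2/(1+W)$ with $W\in\HH$, then $\Re\tau>|\tau|^2/2$. Hence the curve $W\mapsto2x_s/(1+W)$ lies in $D$. Lemma \ref{mass}(i), at $W=1$, gives $u(x_s)\ge\sigma(q)/(2s^2)$. By \eqref{small}, $Y(x_s)=o(s^2)$, and (a) follows.

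(b) \emph{The series $P_1$ has weight greater than $1$.}

Suppose that its lowest part $S$ has weight $e\le1$. Put $v_s=\pm s^{1-\mu_*/2}$ and $\eps=|v_s|s^e$, so that $s^2=o(\eps)$. Each $P_k$ has weight at least $2\mu_*$. Therefore, as $s\to0$,
$$
\eps^{-1}r(s^\kappa\zeta,iv_s+\eps\omega)\to\pm S(\zeta)-\Re\omega
$$
locally in $\mathcal C^2$. By pseudoconvexity, $S$ and $-S$ are both plurisubharmonic. This is impossible for a nonzero sum of mixed monomials.

Let $P$ be the part of $P_0$ of weight $2$. A term $z^\alpha\partial_j$ of $E$ has weight $(1-\theta)(|\alpha|-1)\ge0$. Let $E^0$ be the part of $E$ of weight $0$. By (a) and (b), the last three terms of \eqref{eq1} have weight greater than $2$. So
$$
(E^0+\overline{E^0})P=2P .
$$
The semisimple part of $E^0$ is $\sum\lambda_jz_j\partial_j$. Hence every monomial of $P$ has $\mu$-weight $2$.

If $\theta<1$, these monomials have weight $2$ for two values of the parameter, hence for all. The other monomials of $P_0$ have weight greater than $2$, and only finitely many of them have degree less than $2/\mu_*$. So we could increase $\theta$, a contradiction.

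Thus $\theta=1$. From now on, all weights are $\mu$-weights. We have
\begin{equation}\label{euler}
(E+\overline E)P=2P .
\end{equation}
The polynomial $P$ is plurisubharmonic, since $s^{-2}r(s^\mu\zeta,s^2\omega)\to P(\zeta)-\Re\omega$. By (b), there is $\eta\in(0,1)$ such that
\begin{equation}\label{approx}
t^2\Phi(t^{-\mu}\xi,v)=P(\xi)+O\bigl(t^{-\eta}(1+|\xi|)^N\bigr)
\end{equation}
for $t$ large, $|v|\le2/t$ and $t^{-\mu}\xi$ near $0$.

{\bf Step 3.} \emph{The domain $\Omega=\{(\zeta,\omega):\Re\omega>P(\zeta)\}$ embeds in $D$.}

Take $k>N/\eta$ so large that $\mu_j+1/k<1$ whenever $\mu_j<1$. Let $x(t)$ be the corresponding orbit from Lemma \ref{orbit}, and put $\xi_t=t^\mu z(t)$. Then $\xi_t=O(t^{1/k})$, and the components of $\xi_t$ with $\mu_j<1$ tend to $0$. Write
$$
P(\xi_t+\zeta)=P(\xi_t)+\Re h_t(\zeta)+P^t(\zeta),
$$
where $h_t$ is a holomorphic polynomial with $h_t(0)=0$, and $P^t$ has only mixed terms.

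The coefficients of the Levi form of $P$ have weight less than $2$. So this form is affine in the variables of weight $1$. Being nonnegative, it does not depend on them. It follows that $P^t\to P$. Define
$$
S_t(\zeta,\omega)=\Bigl(z(t)+t^{-\mu}\zeta,\ i\Im w(t)+t^{-2}\bigl(\omega+P(\xi_t)+h_t(\zeta)\bigr)\Bigr).
$$
By \eqref{approx}, locally uniformly on $\C^n$,
\begin{equation}\label{limit}
t^2\,r\circ S_t\to P(\zeta)-\Re\omega .
\end{equation}
Moreover, $x(t)=S_t(0,\omega_t)$ with $\omega_t$ real, and $\omega_t=-t^2r(x(t))+o(1)\asymp1$.

The injective maps $F_t=\psi_{-it}\circ S_t$ are eventually defined on each compact subset of $\Omega$, and $F_t(0,\omega_t)=x_0$. Since $\det S_t'=t^{-2-\sum\mu_j}$, Lemma \ref{orbit} gives $|\det F_t'(0,\omega_t)|\asymp1$. By the theorems of Montel and Hurwitz and by tautness, $F_t$ converges along a sequence $t\to\infty$ to an injective holomorphic map $F:\Omega\to D$. In particular, $\Omega$ contains no nonconstant entire curve.

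{\bf Step 4.} \emph{Every monomial of $P$ has holomorphic weight $1$.}

Write $P=\sum_{\beta\ne0}p_\beta(z)\bar z^\beta$. Each nonzero $p_\beta$ is weighted homogeneous, of weight in $(0,2)$. If the $p_\beta$ had a common zero $z\ne0$, the entire curve $\tau\mapsto(e^{\tau\mu}z,1)$ would lie in $\Omega$. So the map $(p_\beta)_\beta$ is proper, and its fibers are finite.

By (a), the field $C$ has weight $e>1$. Suppose that $e<2$, and let $C_e\neq0$ be its lowest part. By \eqref{eq0}, $C_eP=\overline C_eP$, and therefore
$$
C_e^2P=C_e\overline C_eP=\overline C_e^{\,2}P .
$$
The monomials on the left have holomorphic weight greater than $2$, and those on the right have holomorphic weight less than $2$. So the middle term vanishes. This term is the Levi form of $P$ on the vector $C_e$. Since $P$ is plurisubharmonic, $\bar\partial(C_eP)=0$, that is, $C_ep_\beta=0$ for all $\beta$. This contradicts the finiteness of the fibers.

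Thus $C$ has weight at least $2$. Let $C_2$ be its part of weight $2$, possibly zero. The terms of weight $4$ in \eqref{eq0} give
\begin{equation}\label{nil}
\mathcal DP=PS,\qquad\mbox{where }\ \mathcal D=C_2-\overline C_2,\quad S=(E-\overline E)P .
\end{equation}
By \eqref{euler}, $S=2P-2\overline EP$. So the coefficients of $S$, as a polynomial in $\bar z$, are linear combinations of the $p_\beta$.

Now take the terms of holomorphic weight greater than $2$ in \eqref{nil}. We see that $C_2p_\beta$ is a linear combination of products $p_\gamma p_{\gamma'}$ whose weight exceeds that of $p_\beta$ by $2$. Both factors then have larger weight than $p_\beta$. By descending induction on the weight, each $p_\beta$ is annihilated by a power of $C_2$, and so are $P$ and $S$. As $\overline P=P$ and $\overline S=-S$, they are also annihilated by a power of $\overline C_2$, and hence by a power of $\mathcal D$.

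Suppose that $S\ne0$. Let $i$ and $j$ be maximal with $\mathcal D^iP\ne0$ and $\mathcal D^jS\ne0$. By \eqref{nil} and the Leibniz rule,
$$
0=\mathcal D^{i+j+1}P=\tbinom{i+j}{i}\,\mathcal D^iP\cdot\mathcal D^jS\ne0 .
$$
This contradiction shows that $S=0$, so $EP=P$ by \eqref{euler}. Passing to the semisimple part of $E$ proves the claim.

Consequently, $P(e^{\tau\mu}z)=e^{2\Re\tau}P(z)$. Since $\Omega$ contains no nonconstant entire curve, $P(z)>0$ for $z\ne0$. Restricting $P$ to the coordinate axes, we see that the numbers $m_j=1/\mu_j$ are integers. The map
$$
(\zeta,\omega)\mapsto\left(\Bigl(\frac2{1+\omega}\Bigr)^{\mu}\zeta,\ \frac{1-\omega}{1+\omega}\right)
$$
is a biholomorphism from $\Omega$ onto the polynomial ellipsoid $\{|w|^2+P(z)<1\}$.

{\bf Step 5.} \emph{The map $F$ is onto.}

Let $\varrho\in PSH(D)$ satisfy $-\varrho\asymp\delta^{\eta_0}$ for some $\eta_0>0$. We let $t\to\infty$ along the sequence of Step 3. By \eqref{limit}, the negative plurisubharmonic functions $t^{2\eta_0}\varrho\circ\psi_{it}$ are bounded above by a negative constant on a small ball in $F(\Omega)$. As in \eqref{lower}, the same then holds on each compact subset of $D$. Using \eqref{limit} again, we find that for each compact set $K\subset D$,
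$$
\Re\omega-P(\zeta)\ge c_K>0\quad\mbox{on }F^{-1}(K).
$$

Let $F(\zeta_j,\omega_j)$ tend to a point of $D\setminus F(\Omega)$. Then $(\zeta_j,\omega_j)$ has no cluster point in $\Omega$. Since $P$ is nonnegative and proper, the last inequality forces $|\omega_j|\to\infty$. So the function $(1/\omega)\circ F^{-1}$, extended by zero, is continuous on $D$. By Rad\'o's theorem it is holomorphic. It is not constant and its real part is nonnegative, so it has no zeros. Hence $F(\Omega)=D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{flow} and Theorem \ref{model}, $D$ is biholomorphic to a polynomial ellipsoid. The latter is bounded and pseudoconvex, with real-analytic boundary. So it is of finite type \cite{DF2}, and its Bergman projection preserves smoothness up to the boundary \cite{Cat}.

By Bell's theorem \cite{Be}, a biholomorphism between two bounded, smooth, pseudoconvex domains extends to a diffeomorphism of the closures as soon as one of them has this property. Such a diffeomorphism preserves the type of boundary points.
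\end{proof}

\end{document}
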